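\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\Ham}{\mathrm{Ham}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\HF}{\mathrm{HF}}
\newcommand{\QH}{\mathrm{QH}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\crit}{\mathrm{crit}}
\DeclareMathOperator{\osc}{osc}

\title{Biran flats and the large scale geometry\\ of arithmetic spectral metrics}
\author{Claude}
\date{Autonomous unpublished manuscript}

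\begin{document}
\maketitle

\begin{abstract}
Let $(M,\omega)$ be a closed monotone symplectic manifold. Over a subring of $\Q$, the spectral metric on $\Ham(M,\omega)$ may contain infinite dimensional quasi-flats even though it is bounded over every field. In this paper, we ask what else it contains. For $M=\CP^m\times\CP^m$ with $m$ even, we determine the spectral metric of the diagonal idempotent over $\Z_{(2)}$ up to an additive constant. It is that of the Banach space $C([0,1])/\R$, and every Hamiltonian diffeomorphism lies at uniformly bounded distance from one generated by a function of the Biran radius. The same description holds for the Hamiltonian orbit of the Clifford torus. For $\CP^n$, the spectral norm over $\Z$ agrees, up to an error of $4$, with the oscillation of a continuous function on the Berkovich spectrum of $\Z$. The proofs rest on a local-global principle, valid on all closed monotone manifolds with torsion-free cohomology, and on a sharp bound for the boundary depth of the Clifford torus.
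\end{abstract}

\tableofcontents

\section{Introduction}

Let $(M,\omega)$ be a closed symplectic manifold. The group $\Ham(M,\omega)$ carries two well-known bi-invariant metrics, the Hofer metric and the spectral metric, and a basic problem is to describe what they look like from far away. Most results in this direction are lower bounds: one constructs a large flat, or a free group, and shows that it is undistorted. See, for instance, \cite{Ush13,PS23,PS26}. Matching upper bounds, which would say that nothing else is present, are mainly available when the metric is bounded. This is the case for the spectral metric of $\CP^n$ over a field \cite{EP03}.

Recent work has produced an intermediate situation. Kawamoto and Shelukhin \cite{KS24} found that the spectral metric of $\CP^n$, $n\geq2$, becomes unbounded over $\Z$. Jo and Kang \cite{JK26} then showed that, on many Fano manifolds, functions of the radius in a Biran decomposition form an infinite dimensional quasi-flat for this metric. We call it a \emph{Biran flat}. Sun \cite{Sun26} deformed the action filtration on $\CP^n$ by a $p$-adic valuation and obtained a continuum of independent quasimorphisms. These results raise two questions. Do the $p$-adic invariants account for the whole spectral metric? How much of the group does a Biran flat occupy? We answer the first question affirmatively. For the second, we exhibit a family of examples in which the flat is, coarsely, everything.

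\medskip

Our setting is as follows. The manifold $M$ is closed, connected, of dimension $2n$, and satisfies $c_1^{TM}=\tau\omega$ on $\pi_2(M)$ with $\tau>0$. We fix a subring $R\subsetneq\Q$ such that $\mathrm H^*(M;R)$ is torsion-free, and a nonzero idempotent $e\in\QH^0(M;R)$. With the cohomological conventions of \cite{JK26}, let $c_R(e;H)$ be the spectral invariant of $e$, and let $\overline H_t=-H_{1-t}$. We put
\[
\widetilde\gamma_{R,e}(H):=-c_R(e;H)-c_R(e;\overline H),\qquad
\gamma_{R,e}(\phi):=\inf\{\widetilde\gamma_{R,e}(H)\mid \phi_H^1=\phi\}.
\]
For $e=1$, this is the usual spectral norm $\gamma_R$. In general, $\gamma_{R,e}$ is symmetric, subadditive, conjugation invariant, and at most $\gamma_\Z$ plus a constant. It need not vanish at the identity, which plays no role on the large scale.

Let $X_R$ be the Berkovich spectrum of $R$ with its trivial norm. This is a compact tree with one branch $\{(p,\eta)\mid 0\leq\eta\leq\infty\}$ for each prime $p$ that is not invertible in $R$. The branches are joined at $\eta=0$, and a neighborhood of this point contains all but finitely many of them. For $\eta<\infty$, the point $\xi=(p,\eta)$ stands for the field $\Q_p$ with the valuation $\eta\cdot\mathrm{ord}_p$. The point $(p,\infty)$ stands for $\F_p$ with the trivial valuation. Following \cite{Sun26}, we add this valuation to the action and obtain a spectral invariant $c_\xi(e;H)$, see Section \ref{sec:floer}. Its homogenization is
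\[
\mu_\xi(H):=\lim_{k\to\infty}\frac{c_\xi(e;H^{\#k})}{k},
\]
where $\#$ denotes concatenation. In the two families of examples below, the function $\xi\mapsto\mu_\xi(H)$ is continuous, and it depends only on $\phi_H^1$ up to an additive constant. Thus we have a map
\[
\Phi:\Ham(M,\omega)\longrightarrow C(X_R)/\R .
\]
We equip the target with the norm $\osc f=\max f-\min f$.

\subsection{A complete description for products of projective spaces}

Let $m\geq2$ be even, and let $M=\CP^m\times\CP^m$, where lines in both factors have area one. We take $R=\Z_{(2)}$, the ring of fractions with odd denominator. Let $h_1,h_2$ be the hyperplane classes. In quantum cohomology, the element $\sigma=h_2h_1^{-1}$ satisfies $\sigma^{m+1}=1$. We use the \emph{diagonal idempotent}
\begin{equation}\label{eq:e}
e=\frac{1}{m+1}(1+\sigma+\dots+\sigma^m),
\end{equation}
which cuts out the summand on which $h_1=h_2$.

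The hypersurface $D=\{\sum z_iw_i=0\}$ is a hyperplane section of degree one. Its skeleton is the Lagrangian anti-diagonal $\Delta=\{w=\bar z\}$. By \cite{Bir01}, $M\setminus\Delta$ is an open symplectic disk bundle over $D$ whose fibers have area one. Let $F:M\to[0,1]$ be the squared radius of this bundle, extended by $1$ on $\Delta$. A Hamiltonian is \emph{radial} if it has the form $f\circ F$, where $f$ is smooth and constant near $1$. We set
\[
\rho_\crit=\frac1{m+1},\qquad \eta_*=1-\rho_\crit=\frac{m}{m+1},
\]
and write $\mu_\eta$ for $\mu_{(2,\eta)}$.

\begin{theorem}\label{thm:main}
In this setting, $\mu_\eta=\mu_\infty$ for all $\eta\geq\eta_*$, so that $\Phi$ takes values in $C([0,\eta_*])/\R$. There is a constant $C$, depending only on $m$, such that the following hold for all $\phi,\psi\in\Ham(M,\omega)$.
\begin{enumerate}[(a)]
\item $\osc\Phi(\phi)\leq\gamma_{R,e}(\phi)\leq\osc\Phi(\phi)+C$.
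\item $\osc\big(\Phi(\phi\psi)-\Phi(\phi)-\Phi(\psi)\big)\leq C$.
\item $\mu_\eta(f\circ F)=f(\rho_\crit+\eta)$ for every radial Hamiltonian $f\circ F$ and every $0\leq\eta\leq\eta_*$.
\item There is a radial Hamiltonian $H$ with $\gamma_{R,e}\big((\phi_H^1)^{-1}\phi\big)\leq C$.
\end{enumerate}
In particular, $\Phi$ has dense image and preserves distances up to an additive constant.
\end{theorem}

We are not aware of an earlier example of an unbounded spectral metric on a closed manifold whose large scale geometry has been determined. The idempotent disappears from the statement when we pass to Lagrangians. Let $T\subset M$ be the product of the Clifford tori, and let $\ell_R(1;H)$ be the spectral invariant of the unit of $\QH^*(T;R)$. The spectral distance on the Hamiltonian orbit of $T$ is
\[
d_R(\phi(T),\psi(T)):=\inf\big\{-\ell_R(1;H)-\ell_R(1;\overline H)\mid \phi_H^1(T)=\phi^{-1}\psi(T)\big\}.
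\]

\begin{theorem}\label{thm:orbit}
The difference $d_R(\phi(T),\psi(T))-\osc(\Phi(\phi)-\Phi(\psi))$ is uniformly bounded. Hence, over $\Z_{(2)}$, the Hamiltonian orbit of $T$ is quasi-isometric to $C([0,1])/\R$ with multiplicative constant one. The images of $T$ under radial Hamiltonian flows are coarsely dense in it.
\end{theorem}

\begin{cor}\label{cor:main}
In the setting of Theorem \ref{thm:main}, the following hold.
\begin{enumerate}[(a)]
\item Every $\phi\in\Ham(M,\omega)$ is within $\gamma_{R,e}$-distance $C$ of an autonomous Hamiltonian diffeomorphism, and hence of a $k$-th power for every $k$.
\item Let $\mathfrak q$ be a homogeneous quasimorphism on $\Ham(M,\omega)$ such that $|\mathfrak q|\leq A\gamma_{R,e}+A'$ for some constants $A,A'$. Then $\mathfrak q(\phi)=\int\Phi(\phi)\,d\lambda$ for a unique signed Borel measure $\lambda$ of total mass zero on $[0,\eta_*]$. Every such measure occurs.
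\end{enumerate}
\end{cor}
\begin{proof}
Statement (a) is a consequence of Theorem \ref{thm:main}.(d). For (b), parts (a) and (b) of the theorem show that every $\lambda$ defines a quasimorphism of the required kind. Conversely, $\mathfrak q$ is additive on the abelian group of radial Hamiltonians. By homogeneity and parts (a) and (c), its value on $f\circ F$ is bounded by $A\osc(f|_{[\rho_\crit,1]})$. By the Riesz representation theorem, there is a unique $\lambda$ such that $\mathfrak q-\int\Phi\,d\lambda$ vanishes on this group. By part (d), the difference is a bounded homogeneous quasimorphism, and thus zero.
\end{proof}

Corollary \ref{cor:main}.(a) should be compared with the conjecture of Polterovich and Shelukhin \cite{PS16} that autonomous maps are never coarsely dense in the Hofer metric. For $S^2$, this conjecture was recently proved in \cite{PS26}.

\subsection{Projective space over the integers}

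We next consider the unit class and all primes at once.

\begin{theorem}\label{thm:cpn}
Let $M=\CP^n$ with lines of area one, $R=\Z$, and $e=1$. For all $\phi,\psi\in\Ham(M,\omega)$,
\[
\osc\Phi(\phi)\leq\gamma_\Z(\phi)\leq\osc\Phi(\phi)+4,\qquad
\osc\big(\Phi(\phi\psi)-\Phi(\phi)-\Phi(\psi)\big)\leq4 .
\]
If $n$ is even and $p\nmid n+1$, then $\mu_{(p,\eta)}=\mu_{(p,\infty)}$ for all $\eta\geq\frac{n}{2n+2}$.
\end{theorem}

\begin{cor}\label{cor:comm}
Every commutator in $\Ham(\CP^n)$ satisfies $\gamma_\Z([\phi,\psi])\leq8$. In particular, all asymptotic cones of $(\Ham(\CP^n),\gamma_\Z)$ are abelian.
\end{cor}
\begin{proof}
Each $\mu_\xi$ is a homogeneous quasimorphism. Thus $\Phi(\phi\psi\phi^{-1})=\Phi(\psi)=-\Phi(\psi^{-1})$, and $\osc\Phi([\phi,\psi])\leq4$.
\end{proof}

\subsection{A local-global principle}

The upper bounds above come from a statement that needs no assumption on the quantum product. Define
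\[
\Gamma_e(H):=\sup_{\xi,\xi'\in X_R}\big(-c_\xi(e;H)-c_{\xi'}(e;\overline H)\big).
\]

\begin{theorem}\label{thm:hasse}
Let $(M,\omega)$ be closed and monotone with $\mathrm H^*(M;R)$ torsion-free. Then every Hamiltonian $H$ satisfies
\[
\Gamma_1(H)\leq\widetilde\gamma_{R,1}(H)\leq3\,\Gamma_1(H).
\]
\end{theorem}

We outline the proof of Theorem \ref{thm:main}. In Section \ref{sec:patch}, we patch optimal cocycles for the various points of $X_R$ into a single cocycle over $R$. This embeds the group coarsely into $C(X_R)/\R$. In Section \ref{sec:threshold}, we show that the functions in the image are constant beyond the weight $\eta_*$. The key point is to choose a Floer class of maximal determinant in the Clifford algebra $\QH^*(T)$. In Section \ref{sec:flat}, we show that the Biran flat sees every weight up to the same value $\eta_*$. The coincidence of these two thresholds is what makes the description complete.

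Several ingredients come from earlier work. The invariants $c_\xi$ on $\CP^n$, their continuity in $\eta$, and their quasimorphism property are due to Sun \cite{Sun26}, building on \cite{EP03}. He proved that they are constant for $\eta\geq\frac n{n+1}$, and Proposition \ref{prop:threshold} runs his lifting argument in a Lagrangian complex. The flat and the critical radius are those of \cite{JK26}, although we analyze them by a different method. Lemma \ref{lem:depth} adapts an argument of Kislev and Shelukhin \cite{KS21}. Spectral invariants of commutators were first bounded by Entov \cite{Ent04} by means of the quantum Euler class, which is not invertible over $\Z$ for $\CP^n$. The patching argument is modeled on Tate's acyclicity theorem.

Our results have clear limits. We do not determine the image of $\Phi$ in Theorem \ref{thm:cpn}, see Remark \ref{rem:gap}. On $\CP^m\times\CP^m$, we treat neither the other idempotents nor the odd primes. We also obtain no upper bounds for the Hofer metric.

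\section{Floer cohomology over valued fields}\label{sec:floer}

\subsection{Arithmetic spectral invariants}

For a nondegenerate Hamiltonian $H$, the complex $\CF^*(H)$ is freely generated over $\Z$ by capped orbits. The action is $\cA_H([x,\bar x])=\int\bar x^*\omega+\int H_t(x(t))\,dt$, and the differential increases it. We choose the grading so that the PSS isomorphism $\QH^*(M)\cong\HF^*(H)$ preserves degrees. By monotonicity, each $\CF^k(H)$ has finite rank. We write $q$ for the Novikov variable.

Let $(\K,v)$ be a field with a non-archimedean valuation $v:\K\to\R\cup\{\infty\}$, possibly trivial. The \emph{level} of a cochain in $\CF^k(H)\otimes\K$ is
\[
\cL_v\Big(\sum_x a_x x\Big):=\min_x\big(\cA_H(x)+v(a_x)\big).
\]
We denote by $\HF^*_{>a}(H;v)$ the cohomology of the subcomplex of level greater than $a$. For a nonzero homogeneous class $\alpha$, we let $c_v(\alpha;H)$ be the supremum of the levels of its representatives. The invariant $c_R$ is defined in the same way, using cochains over $R$ and the action alone. For $\xi\in X_R$, we write $\cL_\xi$ and $c_\xi$ for the objects associated with the corresponding valued field. Clearly $c_\xi(e;H)\geq c_R(e;H)$.

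The differential, the continuation and PSS maps, the pair of pants product, and the homotopies between their compositions all have integer matrices. Their action estimates hold for each nonzero matrix entry. Since $v\geq0$ on $\Z$, the same estimates hold for $\cL_v$. Hence the standard properties \cite{Oh05,EP03,Zap15} take the following form; compare \cite[Section 2]{Sun26}. As usual, degenerate Hamiltonians are treated by approximation, and filtered maps are defined up to an arbitrarily small loss.

\begin{enumerate}[(F1)]
\item We have $\int\min_M(H_t-K_t)\,dt\leq c_v(\alpha;H)-c_v(\alpha;K)\leq\int\max_M(H_t-K_t)\,dt$. The filtered cohomology and the spectral invariants depend only on the class of $H$ in $\widetilde{\Ham}(M,\omega)$ and on its mean value.
\item There are associative unital products $\HF^*_{>a}(H;v)\times\HF^*_{>b}(K;v)\to\HF^*_{>a+b}(H\#K;v)$ inducing the quantum product. In particular, $c_v(\alpha\alpha';H\#K)\geq c_v(\alpha;H)+c_v(\alpha';K)$.
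\item Let $\langle\alpha,\alpha'\rangle$ be the coefficient of the point class in $\alpha\alpha'$. Then
\[
c_v(\alpha;H)=\inf\big\{v(\langle\alpha,\alpha'\rangle)-c_v(\alpha';\overline H)\mid \alpha'\neq0,\ \deg\alpha+\deg\alpha'=2n\big\}.
\]
\item For $\xi\in X_R$, the groups $\HF^*_{>a}(0;\xi)$ inject into quantum cohomology.
\end{enumerate}

Let us comment on the last two items. The complex of $\overline H$ is dual to that of $H$, and dual generators have opposite actions. A finite dimensional space with an orthogonal basis also has one adapted to any given flag, by Gaussian elimination. Applying this to coboundaries and cocycles gives (F3). For (F4), the torsion-freeness of $\mathrm H^*(M;R)$ implies that the Morse complex over $R$ is the sum of its cohomology and a contractible complex.

\begin{lemma}\label{lem:cont}
For every $H$, the function $\xi\mapsto c_\xi(e;H)$ is continuous on $X_R$. If $H$ is nondegenerate and $\eta<\infty$, then $c_{(p,\eta)}(e;H)\in\cA_H(x)+\eta\Z$ for some generator $x$ of degree zero.
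\end{lemma}
\begin{proof}
By (F1), we may assume that $H$ is nondegenerate. Let $b_1,\dots,b_r$ be a basis of the coboundaries in $\CF^0(H;R)$, and let $z$ represent $e$. The class $e$ is primitive, because an idempotent divisible by $p$ is divisible by all powers of $p$. Since $\QH^0(M;R)$ is torsion-free, $b=b_1\wedge\dots\wedge b_r$ and $z\wedge b$ are primitive vectors.

Extend $\cL_\xi$ to exterior powers by assigning to a wedge of generators the sum of their actions. Using an orthogonal basis adapted to $\langle b_i\rangle\subset\langle z,b_i\rangle$, we see that the spectral invariant is attained, and that
\[
c_\xi(e;H)=\cL_\xi(z\wedge b)-\cL_\xi(b).
\]
The level of a primitive vector is constant on all but finitely many branches. On each branch it is continuous in $\eta$, and it equals the level of the reduction modulo $p$ for large $\eta$. Both claims follow.
\end{proof}

\subsection{Lagrangian spectral invariants}

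Let $L\subset M$ be a closed connected monotone Lagrangian with minimal Maslov number $N_L\geq2$. We assume that $L$ is spin or that the characteristic is two. Its Floer complex is generated by capped chords, and its Novikov variable $t$ has degree $N_L$ and action $N_L/2\tau$. The construction above yields invariants $\ell_v(x;H)$ for $x\in\QH^*(L;\K)$. We refer to \cite{BC09,Zap15,LZ18} for the underlying chain-level operations.

Properties (F1)--(F3) hold with $n$ in place of $2n$. Property (F4) holds for every valued field if $L$ has a pearl complex with zero differential. Moreover, $\QH^*(L)$ is an algebra over $\QH^*(M)$, and
\begin{equation}\label{eq:module}
\ell_v(\alpha\cdot x;H\#K)\geq c_v(\alpha;H)+\ell_v(x;K).
\end{equation}
Finally, if $v$ is trivial and $\QH^*(L;\K)\neq0$, then every autonomous $H$ satisfies
\begin{equation}\label{eq:control}
\ell_v(1;H)\leq\max_L H .
\end{equation}

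\subsection{Boundary depth}

We write $\nu:=c_R(e;0)\leq0$. Multiplication by an optimal representative of $e$ defines a chain map $E$ on $\CF^*(H;R)$. It lowers the action by at most $-\nu$, up to an arbitrarily small error. If $e=1$, then $\nu=0$ and we take $E=\mathrm{id}$.

\begin{lemma}\label{lem:depth}
Let $H$ be nondegenerate and $\epsilon>0$.
\begin{enumerate}[(a)]
\item Let $\xi\in X_R$ and $\delta=-c_\xi(e;H)-c_\xi(e;\overline H)$. For every coboundary $w$, the cochain $E(w)$ has a primitive of level at least $\cL_\xi(w)-\delta+\nu-\epsilon$.
\item Suppose that $L$ has a pearl complex with zero differential. Let $a\in\QH^0(L;\K)$ be invertible, and let $\delta=-\ell_v(a;H)-\ell_v(a^{-1};\overline H)$. Then every coboundary $w$ in the Lagrangian Floer complex of $H$ has a primitive of level at least $\cL_v(w)-\delta-\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
In both cases $\delta\geq0$ by (F2). For (a), let $z$ and $z'$ be optimal representatives of $e$ for $H$ and $\overline H$. By (F1), we may regard $z'w$ as a class in the filtered cohomology of the zero Hamiltonian. Its image in quantum cohomology is zero, so it vanishes by (F4). By associativity, $(zz')w$ vanishes in $\HF^*_{>b}(H;\xi)$ for all $b<\cL_\xi(w)-\delta$.

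By (F4) again, $zz'$ agrees with the representative of $e$ defining $E$ in $\HF^0_{>b}(0;\xi)$ for all $b<\min(-\delta,\nu)$. This proves (a). The proof of (b) is the same, with $z$ and $z'$ representing $a$ and $a^{-1}$.
\end{proof}

\section{Patching along the Berkovich spectrum}\label{sec:patch}

\subsection{The local-global principle}

\begin{theorem}\label{thm:patch}
Let $B(H)=\sup_\xi\big(-c_\xi(e;H)-c_\xi(e;\overline H)\big)$. Then
\[
\min_{\xi\in X_R}c_\xi(e;H)-B(H)+\nu\ \leq\ c_R(e;H)\ \leq\ \min_{\xi\in X_R}c_\xi(e;H).
\]
\end{theorem}
\begin{proof}
Only the first inequality needs proof, and we may assume that $H$ is nondegenerate. Fix a number $a$ smaller than its left-hand side, and a prime $p$ that is not invertible in $R$. Choose $\Theta>0$ larger than $\cA_H(x)-a$ for every generator $x$ of degree zero. We write $\cL_\eta$ for $\cL_{(p,\eta)}$ and work over $\Q_p$.

The level of a fixed cochain is continuous in $\eta$. By compactness, there is a partition $0=\eta_0<\dots<\eta_r=\Theta$ with the following property. For each $i$, some cocycle $z_i'$ representing $e$ has level at least $\min_\xi c_\xi(e;H)-\epsilon$ on all of $[\eta_{i-1},\eta_i]$. Put $z_i=E(z_i')$, which also represents $e$. We apply Lemma \ref{lem:depth}.(a) to $z_i'-z_{i+1}'$ at the weight $\eta_i$. For small $\epsilon$, this gives cochains $w_1,\dots,w_{r-1}$ with
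\[
dw_i=z_i-z_{i+1},\qquad \cL_{\eta_i}(w_i)>a,\qquad \cL_\eta(z_i)>a\ \text{ for }\eta\in[\eta_{i-1},\eta_i].
\]

Write $w_i=w_i^++w_i^-$, where $w_i^+$ consists of the terms whose coefficients lie in $\Z_p$. The level of $w_i^+$ is nondecreasing in $\eta$, and that of $w_i^-$ is nonincreasing. Therefore
\[
\cL_\eta(w_i^+)>a\ \text{ for }\eta\geq\eta_i,\qquad \cL_\eta(w_i^-)>a\ \text{ for }\eta\leq\eta_i.
\]
Now consider the cocycle
\[
z:=z_i+\sum_{j<i}dw_j^+-\sum_{j\geq i}dw_j^- .
\]
It does not depend on $i$, because passing from $i$ to $i+1$ adds $z_{i+1}-z_i+dw_i=0$. The $i$-th expression shows that $\cL_\eta(z)>a$ on $[\eta_{i-1},\eta_i]$. Hence $\cL_\eta(z)>a$ on $[0,\Theta]$.

At $\eta=0$, this says that all generators in $z$ have action greater than $a$. At $\eta=\Theta$, it says that all coefficients of $z$ have $p$-adic order greater than $-1$. Thus $z$ is defined over $\Z_p$. By torsion-freeness, it represents $e$ over $\Z_p$.

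Let $Q$ be the cokernel of $\HF^0_{>a}(H;R)\to\QH^0(M;R)$. Since $\Z_p$ is flat over $R$, we have shown that $e$ vanishes in $Q\otimes_R\Z_p$ for every prime $p$ of $R$. As $Q$ is finitely generated, $e$ vanishes in $Q$. Hence $c_R(e;H)\geq a$.
\end{proof}

Applying Theorem \ref{thm:patch} to $H$ and $\overline H$, we obtain
\begin{equation}\label{eq:gamma}
\Gamma_e(H)\leq\widetilde\gamma_{R,e}(H)\leq\Gamma_e(H)+2B(H)-2\nu .
\end{equation}
Since $B(H)\leq\Gamma_e(H)$, this proves Theorem \ref{thm:hasse}.

\subsection{Idempotents of rank one}

We say that $e$ has \emph{rank one} if $e\,\QH^*(M;R)=R[u,u^{-1}]$ for an element $u$ of degree two. In this case, we put $C_0:=-c_R(u^{-n};0)$.

For $\CP^n$, we have $\QH^*(M;\Z)=\Z[h,h^{-1}]$ with $h^{n+1}=q$. Thus the unit has rank one, and $C_0=1$ since $h^{-n}=q^{-1}h$. For $\CP^m\times\CP^m$, we have $h_1^{m+1}=h_2^{m+1}=q$ and
\[
\QH^*(M;R)=R[h_1,h_1^{-1}][\sigma]/(\sigma^{m+1}-1).
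\]
Thus the idempotent \eqref{eq:e} has rank one, with $u=h_1e=h_2e$.

\begin{prop}\label{prop:rankone}
Suppose that $e$ has rank one. Then each $\mu_\xi$ is a homogeneous quasimorphism, and
\begin{equation}\label{eq:mu}
c_\xi(e;H)\leq\mu_\xi(H)\leq-c_\xi(e;\overline H)\leq c_\xi(e;H)+C_0 .
\end{equation}
The map $\Phi$ is well-defined and satisfies
\[
\osc\Phi(\phi)\leq\gamma_{R,e}(\phi)\leq\osc\Phi(\phi)+4C_0-2\nu,\qquad
\osc\big(\Phi(\phi\psi)-\Phi(\phi)-\Phi(\psi)\big)\leq4C_0 .
\]
\end{prop}
\begin{proof}
Let $(\K,v)$ be the valued field of $\xi$, and let $\alpha\in\QH^{2n}(M;\K)$ satisfy $\langle e,\alpha\rangle\neq0$. Then $e\alpha=\kappa u^n$ for some $\kappa\in\K^\times$. Since $\langle e,u^n\rangle\in R$, we have $v(\langle e,\alpha\rangle)\geq v(\kappa)$. From $\kappa e=u^{-n}\alpha$ and (F2), we get
\[
v(\kappa)+c_\xi(e;\overline H)\geq-C_0+c_\xi(\alpha;\overline H).
\]
Now (F3) gives $c_\xi(e;H)\geq-c_\xi(e;\overline H)-C_0$, which is the last inequality in \eqref{eq:mu}. Together with (F2), it implies
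\[
0\leq c_\xi(e;H\#K)-c_\xi(e;H)-c_\xi(e;K)\leq C_0 .
\]
Hence $\mu_\xi$ is a homogeneous quasimorphism. Superadditivity gives $\mu_\xi(H)\geq c_\xi(e;H)$, and $\mu_\xi(H)=-\mu_\xi(\overline H)$ then gives the middle inequality in \eqref{eq:mu}. In particular, the defect of $\mu_\xi$ is at most $2C_0$. The limit defining $\mu_\xi(H)$ is uniform in $\xi$, so it is continuous by Lemma \ref{lem:cont}.

By \cite[Proposition 2.1]{JK26}, $\widetilde\gamma_{\Z,1}$ is uniformly bounded on Hamiltonian loops. Since $c_\xi(e;H)\geq c_\Z(1;H)+\nu$, so is $\Gamma_e$. By homogeneity, $\mu_\xi$ of a loop is independent of $\xi$. Loops are central in $\widetilde\Ham(M,\omega)$, and homogeneous quasimorphisms are additive on commuting elements. Thus $\Phi$ is well-defined.

Finally, \eqref{eq:mu} gives $B(H)\leq C_0$ and $\osc\Phi(\phi_H^1)\leq\Gamma_e(H)\leq\osc\Phi(\phi_H^1)+2C_0$. We conclude by \eqref{eq:gamma}.
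\end{proof}

This proves Theorem \ref{thm:main}.(a,b) and the inequalities in Theorem \ref{thm:cpn}.

\section{The threshold weight}\label{sec:threshold}

In this section, $m$ is even and $(M,R,e,p)$ is one of the following:
\begin{enumerate}[(i)]
\item $M=\CP^m$, $R=\Z$, $e=1$, and $p\nmid m+1$;
\item $M=\CP^m\times\CP^m$, $R=\Z_{(2)}$, $e$ is given by \eqref{eq:e}, and $p=2$.
\end{enumerate}
In both cases $\tau=m+1$, and the complex dimension $n$ is even. We put
\[
\beta:=\frac{n}{2\tau}.
\]
This equals $\frac{n}{2n+2}$ in case (i), and $\eta_*$ in case (ii).

\subsection{The Floer algebra of the Clifford torus}

Let $T\subset M$ be the Clifford torus, or the product of the two Clifford tori, with its standard spin structure. Its Novikov variable $t$ has degree $2$ and action $1/\tau$. We recall its Floer algebra from \cite{Cho05,BC12}.

Up to an overall sign, each factor contributes $x_1+\dots+x_m+(x_1\cdots x_m)^{-1}$ to the disk potential. The trivial local system is a critical point. Hence the pearl complex of a perfect Morse function has zero differential over $\Z$. The algebra $\QH^*(T;\Z)$ is a Clifford algebra over $\Z[t,t^{-1}]$ on a basis $\theta_1,\dots,\theta_n$ of $\mathrm H^1(T;\Z)$, with relations
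\[
\theta_i\theta_j+\theta_j\theta_i=b_{ij}t,\qquad \theta_i^2=\tfrac12b_{ii}t .
\]
Here $(b_{ij})$ is, up to sign, the Hessian of the potential in logarithmic coordinates. It has one block for each factor, with diagonal entries $2$ and all other entries $1$. Each block has determinant $m+1$, so $(b_{ij})$ is nondegenerate modulo $p$. The pairing in (F3) is $\langle x,y\rangle=\pm\varepsilon(xy)$, where $\varepsilon$ is the coefficient of $\theta_1\cdots\theta_n$.

\begin{lemma}\label{lem:compare}
For every $\xi\in X_R$ and every nonzero homogeneous class $x$ of $T$,
\[
c_\xi(e;H)\leq\ell_\xi(x;H)-\ell_\xi(x;0)\leq-c_\xi(e;\overline H).
\]
\end{lemma}
\begin{proof}
By \eqref{eq:module}, it suffices to show that $e$ acts as the identity. This is clear in case (i). In case (ii), $h_i$ restricts to zero in $\mathrm H^2(T)$, so it acts as $\kappa_it$ for some $\kappa_i\in\Z$. As $h_i$ is invertible, $\kappa_i=\pm1$. Thus $\sigma$ acts as $\pm1$. Since its order $m+1$ is odd, it acts as $1$, and so does $e$.
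\end{proof}

\begin{prop}\label{prop:depth}
Let $\phi_H^1(T)$ be transverse to $T$, and let $\epsilon>0$. In the Lagrangian Floer complex of $H$ over $\F_p$, every coboundary of action at least $b$ has a primitive of action at least $b-\beta-\epsilon$.
\end{prop}
\begin{proof}
Let $\mathbf k$ be an algebraic closure of $\F_p$. Let $(\K,v)$ be the Novikov field over $\mathbf k$ with real exponents, and let $\cO$ be its valuation ring.

Setting $t=1$ identifies $\QH^0(T;\mathbf k)$ with the even Clifford algebra of a quadratic form of even rank with nondegenerate polar form. In every characteristic, this is a product $\mathrm{Mat}_d(\mathbf k)\times\mathrm{Mat}_d(\mathbf k)$, see \cite[Chapter IV]{Knu91}. The graded commutator of $\theta_i$ with any element is a combination of monomials of length less than $n$. Hence $x\mapsto\varepsilon(t^{n/2}x)$ vanishes on commutators in the even Clifford algebra. It is therefore a $\mathbf k$-linear combination of the two matrix traces. We regard $A:=\QH^0(T;\K)$ as an algebra of block diagonal matrices. We have shown that
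\begin{equation}\label{eq:trace}
\varepsilon(t^{n/2}x)\in\cO\quad\text{whenever all eigenvalues of $x\in A$ are integral over $\cO$.}
\end{equation}

Consider the lattice
\[
N:=\{x\in A\mid\ell_v(x;H)\geq0\}.
\]
Since $A$ has an orthogonal basis and the value group is $\R$, $N$ is the $\cO$-span of a basis of $A$. In this basis, the determinant is a nonzero polynomial. The residue field is infinite, so the minimal valuation of the values of a polynomial on $\cO$-points is attained, and it equals the minimal valuation of the coefficients. We may thus choose $a\in N$ minimizing $v(\det a)$. In particular, $a$ is invertible.

Let $y\in N$. For every $s\in\cO$, we have $a+sy\in N$, and hence $\det(1+sa^{-1}y)\in\cO$. Therefore the coefficients of this polynomial in $s$ lie in $\cO$, and the eigenvalues of $a^{-1}y$ are integral. By \eqref{eq:trace},
\[
\langle t^{n/2}a^{-1},y\rangle\in\cO\qquad\text{for all }y\in N.
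\]
By (F3), $\ell_v(t^{n/2}a^{-1};\overline H)\geq0$. Since $t^{n/2}$ has action $\beta$, we obtain
\[
\ell_v(a;H)+\ell_v(a^{-1};\overline H)\geq-\beta .
\]

Lemma \ref{lem:depth}.(b) now provides a primitive over $\K$ of level at least $b-\beta-\epsilon$. Apply to its coefficients the map $\K\to\F_p$ that takes the constant term and then projects $\F_p$-linearly from $\mathbf k$ onto $\F_p$. This does not lower the level and yields a primitive over $\F_p$.
\end{proof}

\subsection{Lifting cocycles}

\begin{prop}\label{prop:threshold}
We have $\mu_{(p,\eta)}=\mu_{(p,\infty)}$ for all $\eta\geq\beta$.
\end{prop}
\begin{proof}
We omit $p$ from the notation. By continuity, we may assume that $\beta<\eta<\infty$. Let $H$ be as in Proposition \ref{prop:depth}, and put $b=\ell_\infty(1;H)$. Lift an optimal representative of the unit from $\F_p$ to an integral cochain $z_0$ with the same support. Then $dz_0=pw_0$, where $w_0$ has action at least $b$.

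We construct integral cochains $z_j,w_j$ such that $dz_j=p^{j+1}w_j$ and $w_j$ has action at least $b-j\eta$. Suppose that they are given for some $j$. Then $w_j$ is a cocycle with torsion cohomology class. Since $\QH^*(T;\Z)$ is torsion-free, it is a coboundary. By Proposition \ref{prop:depth}, its reduction modulo $p$ has a primitive of action at least $b-(j+1)\eta$. Let $y_j$ be an integral lift of this primitive with the same support, and set
\[
z_{j+1}=z_j-p^{j+1}y_j,\qquad w_{j+1}=\frac{w_j-dy_j}{p}.
\]
This completes the induction.

Each correction satisfies $\cL_\eta(p^{j+1}y_j)\geq b$. Hence the $z_j$ converge $p$-adically to a cocycle over $\Z_p$ of level at least $b$. Its class $x$ is congruent to $1$ modulo $p$. In particular, the coefficient of $1$ in $x$ is a $p$-adic unit, so $\ell_\eta(x;0)\leq0$. Using Lemma \ref{lem:compare} twice, we get
\[
c_\infty(e;H)\leq b\leq\ell_\eta(x;H)\leq-c_\eta(e;\overline H).
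\]
By (F1), the inequality between the outer terms holds for every $H$. Homogenizing gives $\mu_\infty(H)\leq\mu_\eta(H)$. Replacing $H$ by $\overline H$ gives the reverse inequality.
\end{proof}

This completes the proof of Theorem \ref{thm:cpn} and proves the first assertion of Theorem \ref{thm:main}.

\section{Computations on the Biran flat}\label{sec:flat}

From now on, we work in the setting of Theorem \ref{thm:main}. Radial Hamiltonians commute, so $f\mapsto\mu_\eta(f\circ F)$ is additive. By (F1), it is monotone, continuous in the uniform norm, and sends $1$ to $1$. Hence there is a probability measure $\lambda_\eta$ on $[0,1]$ with
\[
\mu_\eta(f\circ F)=\int f\,d\lambda_\eta .
\]
We have to show that $\lambda_\eta$ is the Dirac measure at $\rho_\crit+\eta$ for $\eta\leq\eta_*$.

\subsection{The skeleton and the divisor}

\begin{lemma}\label{lem:skeleton}
The measure $\lambda_{\eta_*}=\lambda_\infty$ is the Dirac measure at $1$.
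\end{lemma}
\begin{proof}
The two measures agree by Proposition \ref{prop:threshold}. The Lagrangian $\Delta\cong\CP^m$ is monotone, with minimal Maslov number $2m+2>\dim\Delta+1$. Thus $\QH^0(\Delta;\F_2)=\F_2$. The invertible element $\sigma$ acts on this group as the identity, and hence so does $e$. By \eqref{eq:module} and \eqref{eq:control}, $c_\infty(e;H)\leq\max_\Delta H$ for all autonomous $H$. Therefore $\int f\,d\lambda_\infty\leq f(1)$ for all $f$, which proves the claim.
\end{proof}

\begin{lemma}\label{lem:divisor}
For $\eta<\infty$, we have $\int\rho\,d\lambda_\eta(\rho)\leq\rho_\crit+\eta$.
\end{lemma}
\begin{proof}
Let $f\geq0$ vanish near $1$, with $f(0)>0$ and $-1<f'<0$ wherever $f>0$. Put $H=f\circ F$. The function $F$ generates the fiberwise rotation of period one on $M\setminus\Delta$. Hence, for $0<s\leq1$, all one-periodic orbits of $sH$ are constant, and its action spectrum is $\Z\cup(sf(0)+\Z)$.

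The class $h_1+h_2$ is Poincar\'e dual to $D$, which is the set where $H$ is maximal. For small $s$, its spectral invariant is the Morse-theoretic minimax value $sf(0)$. Since $0<sf(0)<1$, continuity and spectrality give $c_\Z(h_1+h_2;H)=f(0)$.

If $k$ is a multiple of $m+1$, then $(h_1+h_2)^ke=2^kq^{k/(m+1)}e$. By (F2),
\[
k\eta+k\rho_\crit+c_\eta(e;kH)=c_\eta\big((h_1+h_2)^ke;kH\big)\geq kf(0)+\nu .
\]
Thus $\int f\,d\lambda_\eta\geq f(0)-\rho_\crit-\eta$. The lemma follows by letting $f$ tend uniformly to $1-\rho$.
\end{proof}

\subsection{Rescaling about the critical radius}

Put $Y=F-\rho_\crit$, so that $Y=\eta_*$ on $\Delta$. Given $0<y_0<\eta_*$, we choose a smooth function $g:\R\to[0,1]$ with $g=0$ on $(-\infty,0]$ and $g=1$ on $[y_0,\infty)$. We require that, on $(0,y_0)$, the derivative $g'$ first increases strictly and then decreases strictly.

\begin{lemma}\label{lem:scale}
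For $0<\eta<\infty$ and $0<s\leq1$, we have $\mu_{s\eta}(g(Y/s))=\mu_\eta(g(Y))$.
\end{lemma}
\begin{proof}
Fix a positive integer $k$, and let $H_s=sk\,g(Y/s)$. A one-periodic orbit of $H_s$ lies on a level $Y=sy$ such that $j:=-kg'(y)$ is an integer. It winds $j$ times around a fiber. Cap it by the fiber disk, or by a constant disk if $j=0$, and add a sphere of area $l\in\Z$. As in \cite[Section 3.2]{JK26}, its action is $sk\,g(y)+j(\rho_\crit+sy)+l$. The linearized flow is the composition of the $j$-fold rotation with a shear, so the mean index is $2i$, where $i=j+\tau l$. Since $\rho_\crit=1/\tau$, the action equals
\[
sk\big(g(y)-yg'(y)\big)+\frac i\tau .
\]
The first term is the augmented action of \cite{GG09}. By our choice of $g$, the set
\[
S=\big\{k(g(y)-yg'(y))\mid kg'(y)\in\Z\big\}
\]
is finite, and it does not depend on $s$.

The mean index differs from the Conley--Zehnder index by at most $n$. Hence degree zero generators of small nondegenerate perturbations of $H_s$ come from capped orbits with $|i|\leq n$. The set $S+\eta\Z$ is closed and discrete. By Lemma \ref{lem:cont} and (F1), we get
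\[
c_{s\eta}(e;H_s)\in s(S+\eta\Z)+\{i/\tau\mid i\in\Z,\ |i|\leq n\}.
\]

For $r\geq1$, define $G(r)=r\,c_{\eta/r}(e;H_{1/r})$. This function is continuous by Lemma \ref{lem:cont} and (F1). Its graph is contained in a locally finite union of lines whose slopes have absolute value at most $n/\tau$. Hence $G$ is $n/\tau$-Lipschitz, and
\[
\Big|\frac1s\,c_{s\eta}\big(e;sk\,g(Y/s)\big)-c_\eta\big(e;k\,g(Y)\big)\Big|\leq\frac n\tau\Big(\frac1s-1\Big).
\]
The right-hand side is independent of $k$. We divide by $k$ and let $k\to\infty$.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:orbit}}

\begin{proof}[Proof of Theorem \ref{thm:main}]
It remains to prove (c) and (d). Let $\eta=s\eta_*$ with $0<s\leq1$. By Lemmas \ref{lem:scale} and \ref{lem:skeleton},
\[
\mu_\eta(g(Y/s))=\mu_{\eta_*}(g(Y))=1.
\]
Since $g<1$ on $(-\infty,y_0)$, the measure $\lambda_\eta$ is supported in $[\rho_\crit+sy_0,1]$. Letting $y_0\to\eta_*$, we see that it is supported in $[\rho_\crit+\eta,1]$. By Lemma \ref{lem:divisor}, its barycenter is at most $\rho_\crit+\eta$. Hence it is the Dirac measure at this point. The case $\eta=0$ follows by continuity. This proves (c).

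Smooth functions that are constant near $1$ are dense in $C([0,1])$. By (c), for any $\phi$ there is thus a radial $H$ with $\osc(\Phi(\phi)-\Phi(\phi_H^1))\leq1$. Then (a) and (b) give (d), after enlarging $C$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:orbit}]
Write $\gamma_T(H)=-\ell_R(1;H)-\ell_R(1;\overline H)$. The inequality \eqref{eq:module} over $R$, Lemma \ref{lem:compare}, and \eqref{eq:mu} give
\[
c_R(e;H)\leq\ell_R(1;H)\leq\ell_\xi(1;H)\leq\mu_\xi(H)+C_0
\]
for every $\xi$. Therefore
\[
\osc\Phi(\phi_H^1)-2C_0\leq\gamma_T(H)\leq\widetilde\gamma_{R,e}(H).
\]
By the proof of Proposition \ref{prop:rankone}, $\gamma_T(H)-\osc\Phi(\phi_H^1)$ is uniformly bounded.

Suppose that $\phi_K^1(T)=T$. The chords of $K$ form a single family parametrized by $T$. After a small Morse perturbation, the generators have action close to $a_0+j/\tau$ and degree $i_0+2j+i$. Here $a_0,i_0$ are fixed, $j\in\Z$, and $0\leq i\leq n$. The number $\gamma_T(K)$ is a limit of differences between the action of a generator of degree $n$ and that of a generator of degree zero. Hence $\gamma_T(K)\leq n/\tau$. Thus $\osc\Phi$ is bounded on the stabilizer of $T$.

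If $\phi_H^1(T)=\phi^{-1}\psi(T)$, then $(\phi_H^1)^{-1}\phi^{-1}\psi$ lies in this stabilizer. By Theorem \ref{thm:main}.(b), $\Phi(\phi_H^1)$ is at bounded distance from $\Phi(\psi)-\Phi(\phi)$. This proves the first claim. The remaining claims follow from Theorem \ref{thm:main}.(c).
\end{proof}

\begin{remark}\label{rem:gap}
By Theorem \ref{thm:main}.(c), the constant $\beta$ in Propositions \ref{prop:depth} and \ref{prop:threshold} cannot be lowered for $\CP^m\times\CP^m$.

For $\CP^n$ with $n$ even, one can run the proofs of Lemmas \ref{lem:skeleton} and \ref{lem:divisor} with a smooth quadric. Its disk bundle has fibers of area $\frac12$, and its skeleton $\mathbb{RP}^n$ has nonzero Floer cohomology over $\F_2$. One finds that $\lambda_\infty$ is the Dirac measure at $1$, and that $\frac12\int\rho\,d\lambda_\eta\leq\eta+\frac1{n+1}$. Hence the weight beyond which $\mu_{(2,\eta)}$ is constant lies between $\frac{n-1}{2n+2}$ and $\frac{n}{2n+2}$. We do not know its exact value, nor whether the Biran flat of the quadric is coarsely dense over $\Z_{(2)}$.
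\end{remark}

\end{document}
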